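\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Unipotent flows at prime times]{Equidistribution of horospherical and unipotent flows at prime times}
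\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Margulis conjectured that dense unipotent orbits remain equidistributed when they are sampled at prime times. For irreducible lattices in semisimple groups we prove this, at points with prime coordinates, for every horospherical or unipotent group of dimension at least two. For one-parameter flows we prove it outside a set of flows of Hausdorff dimension zero, and we show that the prime orbit is dense with at most countably many exceptions. In particular, on any hyperbolic surface of finite area the prime orbit is dense for all but countably many non-periodic horocycles. The proofs combine Ratner's theorems with a sieve estimate that holds for all sequences of polynomial complexity.
\end{abstract}
\maketitle

\section{Introduction}
In the late 1980s, J.~Bourgain discovered that the pointwise ergodic theorem survives along certain arithmetic sets of density zero. For the primes the result reads as follows. Here and below $p$ denotes a prime, and $\pi(N)$ is the number of primes up to $N$.

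\begin{thm}[Bourgain \cite{Bo88}, Wierdl \cite{Wi}]
Let $T$ be a totally ergodic transformation of a probability space $(X,\mu)$, and let $f\in L^r(\mu)$ with $r>1$. Then for almost every $x\in X$,
\[
\frac{1}{\pi(N)}\sum_{p\le N}f(T^px)\longrightarrow\int_X f\,d\mu .
\]
\end{thm}

For unipotent flows, Ratner's theorems describe every orbit, and Margulis conjectured that the same regularity holds at prime times (see \cite{Ma} and \cite[Question 16]{Go}). Most of the work on this problem concerns the horocycle flow. Sarnak and Ubis \cite{SU} showed that on the modular surface every limit distribution of a non-periodic orbit along the primes is at most ten times the Haar measure, and that the orbit is dense along almost primes. Streck \cite{St} and Zheng \cite{Zh} extended these results, with other constants, to further lattices. Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} proved equidistribution along products of two primes for $SL_2(\Z)$ and for uniform arithmetic lattices, using the effective theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. Kanigowski and Radziwi\l\l\ \cite{KR} proved density along the primes for non-uniform lattices, assuming a quantitative Hardy--Littlewood conjecture.

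For abelian horospherical subgroups of $SL_n(\R)$, McAdam \cite{Mc} proved density of the points with almost prime coordinates, in compact quotients and for Diophantine points in the space of lattices. She raised the question of prime coordinates, which is also posed for $SL_2(\R)\times SL_2(\R)$ by Andritsch \cite{An}. All the results above rest on effective equidistribution. It often enters through Venkatesh's bound for twisted averages \cite{Ve}, which Katz \cite{Ka19} extended to horospherical groups and nilsequences.

In this paper we settle the problem for groups of dimension at least two, and we settle it for one-parameter groups up to a zero-dimensional set of exceptions. No effective equidistribution theorem is used. Accordingly we need no spectral gap, no arithmeticity and no Diophantine condition.

Throughout, $G$ is a connected Lie group with Lie algebra $\fg$, on which we fix a Euclidean norm, $\Gamma\le G$ is a lattice, and $\mu$ is the $G$-invariant probability measure on $X=G/\Gamma$. Measures converge in the weak-$*$ topology.

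\begin{defn}
\begin{itemize}
\item We call $X$ \emph{irreducible} if $G$ is semisimple, with finite center and without compact factors, and $G_1\Gamma$ is dense in $G$ for every non-trivial connected normal subgroup $G_1$. Every lattice in a non-compact simple group with finite center gives an example.
\item Let $\cN$ be the set of $\xi\in\fg$ such that $\ad\xi$ is nilpotent. A \emph{unipotent flow} is the action of $u_t=\exp(t\xi)$ on $X$, where $\xi\in\cN$. For $x\in X$, let $\cN_x$ be the set of $\xi\in\cN$ for which $\exp(\R\xi)x$ is dense in $X$.
\item The \emph{prime orbit} of $x$ is the sequence $(\exp(p\xi)x)_p$. We put
\[
\PP_N(\xi,x)=\frac1{\pi(N)}\sum_{p\le N}\delta_{\exp(p\xi)x},
\]
and we say that the prime orbit \emph{equidistributes} if $\PP_N(\xi,x)\to\mu$.
\end{itemize}
\end{defn}

We use two classical facts freely. By Ratner's theorem \cite{Ra2}, the closure of an orbit of a unipotent flow is an orbit $Lx$ of a closed connected subgroup $L$ containing the flow. It carries an $L$-invariant probability measure, which is ergodic for the flow and with respect to which $\{u_tx\}_{t\ge0}$ equidistributes. By Moore's theorem \cite{Mo}, every non-trivial unipotent flow on an irreducible space is mixing.

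Our first main theorem fixes the initial point and lets the flow vary.

\begin{thm}\label{thm:exceptional}
Let $x\in X$, and assume one of the following:
\begin{enumerate}
\item[(a)] $X$ is irreducible and $S=\cN_x$;
\item[(b)] $X$ is arbitrary and $S=\{s\xi_0: s\in\R\setminus\{0\}\}$ for some $\xi_0\in\cN_x$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(i)] $\PP_N(\xi,x)\to\mu$ for all $\xi\in S$ outside a set of Hausdorff dimension zero.
\item[(ii)] Every sequence $N_j\to\infty$ has a subsequence along which $\PP_{N_j}(\xi,x)\to\mu$ for all but countably many $\xi\in S$. In particular, the prime orbit of $x$ is dense in $X$ for all but countably many $\xi\in S$.
\end{enumerate}
\end{thm}

Case (b) applies to every orbit of every unipotent flow, once $X$ is replaced by the orbit closure. Case (a) can be restated for a fixed flow and a varying point.

\begin{cor}\label{cor:points}
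Let $X$ be irreducible, let $u_t$ be a non-trivial unipotent flow, and let $Z$ be its centralizer in $G$. Among the points whose $u_t$-orbit is dense, those whose prime orbit is not dense lie on countably many $Z$-orbits, and those whose prime orbit does not equidistribute form a set of Hausdorff dimension at most $\dim Z$.

In particular, let $\Gamma$ be any lattice in $SL_2(\R)$. The prime horocycle orbit of a non-periodic point is dense unless the point lies on one of countably many horocycles. It equidistributes unless the point lies in a set of Hausdorff dimension at most $1$.
\end{cor}
\begin{proof}
Write $u_t=\exp(t\xi)$, fix $x\in X$, and put $\psi(g)=\Ad(g^{-1})\xi$. Then $u_tgx=g\exp(t\psi(g))x$. Hence $gx$ is exceptional for $u_t$, in either sense, exactly when $\psi(g)$ is exceptional in case (a) of Theorem~\ref{thm:exceptional}. The fibers of $\psi$ are the cosets $Zg$, which gives the first claim. Since $\psi$ has constant rank, the preimage of a set of dimension zero lies, in local charts, in the product of a set of dimension zero with $\R^{\dim Z}$. This gives the second claim. In $SL_2(\R)$ we have $Z=\{\pm u_t\}$, and non-periodic horocycles are dense.
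\end{proof}

The exceptional set is $Z$-invariant, so any bound smaller than $\dim Z$ would mean that it is empty. Bounds for the dimension of exceptional sets in sparse ergodic theorems for the horocycle flow were obtained earlier by Katz \cite{Ka16}, from quantitative mixing.

We turn to groups of higher dimension, where there are no exceptions.

\begin{defn}
Let $\mathfrak h\subset\cN$ be a subalgebra of dimension $d$, and let $H=\exp\mathfrak h$. Choose a \emph{triangular basis} $\xi_1,\dots,\xi_d$ of $\mathfrak h$, that is, a basis with
\[
[\xi_j,\xi_k]=\sum_{l<\min(j,k)}c_{jk}^{\,l}\,\xi_l ,
\]
and put $u(t_1,\dots,t_d)=\exp(t_1\xi_1)\cdots\exp(t_d\xi_d)$. A sequence of boxes $\prod_j[0,N_j]$ is \emph{admissible} if $\min_jN_j\to\infty$ and the numbers $c_{jk}^{\,l}N_jN_k/N_l$ remain bounded.
\end{defn}

If $H$ is abelian, then every basis is triangular, and the only condition on the boxes is that all their sides tend to infinity. If $H$ is the expanding horospherical subgroup of an $\R$-diagonalizable flow $a_t$, take a basis with $\Ad(a_t)\xi_j=e^{\lambda_jt}\xi_j$ and $\lambda_1\ge\dots\ge\lambda_d>0$. Then $N_j=R^{\lambda_j}$ is admissible, and it gives the usual averaging sets $a_{\log R}\,u([0,1]^d)\,a_{-\log R}$.

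Our second main theorem is a prime number theorem for every dense $H$-orbit.

\begin{thm}\label{thm:horospherical}
Let $X$ be irreducible and let $H$ be as above, with $d\ge2$. If $Hx$ is dense in $X$, then for every $f\in C_c(X)$, along every admissible sequence of boxes,
\[
\frac{1}{\pi(N_1)\cdots\pi(N_d)}\sum_{p_1\le N_1,\,\dots,\,p_d\le N_d}f\big(u(p_1,\dots,p_d)x\big)\longrightarrow\int_Xf\,d\mu .
\]
\end{thm}

For one-parameter flows, the method also gives information at every point with a dense orbit.

\begin{thm}\label{thm:every}
Let $X$ be irreducible, $x\in X$ and $\xi\in\cN_x$.
\begin{enumerate}
\item[(i)] Every limit point of $\PP_N(\xi,x)$ is a probability measure bounded by $C\mu$, where $C$ depends only on $\dim G$.
\item[(ii)] Let $\mathcal O\subset X$ be open and non-empty. For all but $O(\log M)$ of the integers $1\le m\le M$, there are infinitely many primes $p$ with $\exp(mp\xi)x\in\mathcal O$. In particular, the orbit is dense along products of two primes.
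\end{enumerate}
\end{thm}

The arithmetic input for all three theorems is that a combination of orbits which is small at most real times is also small at most primes.

\begin{defn}
A \emph{test function} is a smooth function $f:X\to[-1,1]$ which is constant outside a compact set. For a test function $f$ and a bounded set $\cB\subset\cN$, put
\[
\cF(f,\cB)=\big\{t\mapsto\pm f(\exp(t\xi)y)\ :\ \xi\in\cB,\ y\in X\big\}.
\]
An \emph{average} of a family $\cF$ of functions is a function $t\mapsto\int F_z(t)\,dz$, where $z$ ranges over a probability space and $F_z\in\cF$ depends measurably on $z$.
\end{defn}

\begin{thm}[Transference]\label{thm:transfer}
Let $X$ be arbitrary. There are $\delta=\delta(\dim G)\in(0,1)$ and $C=C(X,f,\cB)$ such that for every average $\Phi$ of $\cF(f,\cB)$ and every interval $I\subset[0,\infty)$ of length $N\ge2$,
\begin{equation}\label{eq:transfer}
\frac{\log N}{N}\sum_{p\in I}\Phi(p)^2\le C\left(\frac1N\int_I\Phi(t)^2\,dt+\frac1N\right)^{\delta}.
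\end{equation}
\end{thm}

The only property of unipotent flows used here is that nearby orbits diverge polynomially. To deduce Theorem~\ref{thm:exceptional}, we show that two nearby flows are almost orthogonal on $[0,N]$ as soon as their distance is much larger than $1/N$. By Theorem~\ref{thm:transfer}, the primes can correlate with only boundedly many almost orthogonal orbits. So at each scale $N$ the exceptions locally fit into boundedly many balls of radius $O(1/N)$.

Several ingredients have well-known antecedents. High moments are combined with a union bound over orbit segments in Sarnak's deduction of M\"obius disjointness from Chowla's conjecture \cite{Sa}. We apply this device to sieve weights, whose correlations can be computed unconditionally in the manner of Montgomery and Vaughan \cite{MV}. Our majorant for the primes is the enveloping form of Selberg's sieve \cite{RR,GT}, and a similar majorant was applied to horocycles in \cite{St}. For circle rotations, Theorem~\ref{thm:transfer} is a weak form of Bourgain's restriction estimate for the primes \cite{Bo89}, and our count of exceptions is the large values argument familiar from that subject. Joinings of rescaled horocycle flows were brought into this area by Bourgain, Sarnak and Ziegler \cite{BSZ}.

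\begin{rem}
We do not prove that the exceptional sets in Corollary~\ref{cor:points} are empty, and this would require further information about the primes. Indeed, the proof of Theorem~\ref{thm:exceptional}(ii) applies to every set of primes of positive lower relative density. For such sets exceptions do occur: by Theorem~\ref{thm:every}(i), the set $\{p: u_px\notin\mathcal O\}$ is an example when $\mathcal O$ is a small ball.
\end{rem}

\subsection*{Structure of the paper}
The transference theorem is proved in \S\ref{sec:transfer}. In \S\ref{sec:exceptional} we establish the orthogonality of nearby flows and deduce Theorem~\ref{thm:exceptional}. Theorems~\ref{thm:horospherical} and~\ref{thm:every} are proved in \S\ref{sec:horospherical} and \S\ref{sec:every}.

\section{Proof of the transference theorem}\label{sec:transfer}
We write $\E$ for the average over a finite set. In this section $q$ denotes a squarefree positive integer, and $\omega(q)$ is its number of prime factors.

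\begin{defn}
Let $A\ge1$ be an integer. A family $\cF$ of functions $\Z\to[-1,1]$ has \emph{polynomial complexity with exponent $A$} if there is a constant $B$ with the following property. For every integer $L\ge1$ there is a set $\mathcal C_L\subset[-1,1]^L$ of at most $BL^A$ elements such that, for all $F\in\cF$ and $n\in\Z$, some $c\in\mathcal C_L$ satisfies
\[
|F(n+h)-c(h)|\le 1/L\qquad(1\le h\le L).
\]
\end{defn}

If $\cF$ has exponent $A$, then the family of products $\cF\cdot\cF$ has exponent $2A$, as one sees by multiplying and truncating elements of $\mathcal C_{2L}$. The square of an average of $\cF$ is an average of $\cF\cdot\cF$.

\begin{lem}\label{lem:complexity}
Let $D=\dim G$. The restriction of $\cF(f,\cB)$ to $\Z$ has polynomial complexity with exponent $2D(D+2)+1$.
\end{lem}
\begin{proof}
Give $X$ the metric induced by the right-invariant Riemannian metric of $G$. Then $f$ is Lipschitz, and translation by $g$ is $\|\Ad g\|$-Lipschitz. Let $\xi,\xi'\in\cB$ and $|t|\le L$. By nilpotency, $\|\Ad\exp(t\xi)\|\ll L^D$. The path $s\mapsto\exp(s\xi)\exp((t-s)\xi')$ has speed $\|\Ad(\exp s\xi)(\xi-\xi')\|$. Therefore
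\begin{equation}\label{eq:divergence}
\operatorname{dist}\big(\exp(t\xi)y,\exp(t\xi')y'\big)\ll L^{D+1}\big(\|\xi-\xi'\|+\operatorname{dist}(y,y')\big).
\end{equation}
Let $f$ be constant outside the compact set $\Omega$. If $L$ consecutive points of an orbit avoid $\Omega$, then $f$ takes this constant value on all of them. Otherwise the values of $f$ on these points are $f(\exp((h-h_0)\xi)y)$, $1\le h\le L$, for some $1\le h_0\le L$ and $y\in\Omega$. Move $\xi$ and $y$ to the nearest points of $\eta L^{-D-2}$-dense subsets of $\cB$ and $\Omega$, where $\eta$ is a small constant. By \eqref{eq:divergence} the values change by at most $1/L$. Both subsets can be taken of size $O(L^{D(D+2)})$.
\end{proof}

We use the normalized Ramanujan sums
\[
e_q(n)=\prod_{p\mid q}e_p(n),\qquad
e_p(n)=\begin{cases}1&\text{if }p\mid n,\\ -1/(p-1)&\text{if }p\nmid n.\end{cases}
\]
The function $e_q$ is $q$-periodic and bounded by $1$, and it has mean zero if $q>1$.

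\begin{lem}\label{lem:correlation}
Let $k\ge2$ and $Q\ge1$ be integers, and let $w=\sum_{Q\le q<2Q}\alpha_qe_q$ with $\alpha_q\in[-1,1]$. Let $I$ consist of $N\ge Q^{2k+1}$ consecutive integers, and let $h_1,\dots,h_k\in[1,Q]$ be integers. Then for every $\eps>0$,
\[
\Big|\E_{n\in I}\prod_{j=1}^kw(n+h_j)\Big|\ll_{k,\eps}
\begin{cases}Q^{-1+\eps}&\text{if some $h_j$ differs from all the others,}\\ Q^{\eps}&\text{in general.}\end{cases}
\]
\end{lem}
\begin{proof}
Expanding the product gives at most $Q^k$ terms $\prod_j\alpha_{q_j}e_{q_j}(n+h_j)$. Each is bounded by $1$ and has period at most $(2Q)^k$. Replacing the average of each term by its mean over a period costs $O_k(Q^{2k}/N)=O_k(1/Q)$ in total. By the Chinese remainder theorem, that mean has absolute value at most $\prod_{p<2Q}m_p(J_p)$, where $J_p=\{j:p\mid q_j\}$ and
\[
m_p(J)=\Big|\E_{n\bmod p}\prod_{j\in J}e_p(n+h_j)\Big|\qquad(J\subset\{1,\dots,k\}).
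\]
The sets $J_p$ determine $q_1,\dots,q_k$. We have $m_p(\emptyset)=1$, and $m_p(J)\le\E|e_p|=2/p$ for $J\ne\emptyset$. So the total is at most $\prod_{p<2Q}(1+2^{k+1}/p)\ll Q^\eps$.

Suppose now that, say, $\Delta=\prod_{j\ge2}(h_1-h_j)$ is non-zero. Inserting the factor $q_1/Q\ge1$, we bound the total by
\begin{equation}\label{eq:euler}
\frac1Q\prod_{p<2Q}\Big(\sum_{J\not\ni1}m_p(J)+p\sum_{J\ni1}m_p(J)\Big).
\end{equation}
Every factor of this product is at most $2^{k+1}$. Let $p\nmid\Delta$. We have $m_p(\{1\})=0$, and if $J$ contains $1$ and some $j\ne1$, then
\[
m_p(J)\le\E_{n\bmod p}|e_p(n+h_1)e_p(n+h_j)|=\frac{2}{p(p-1)}+\frac{p-2}{p(p-1)^2}\le\frac6{p^2}.
\]
So the factor at such a prime is at most $1+2^{k+2}/p$. Since $0<|\Delta|\le Q^k$, the primes dividing $\Delta$ contribute $O(Q^{\eps/2})$ by the divisor bound. Hence \eqref{eq:euler} is $O(Q^{-1+\eps})$.
\end{proof}

The next proposition says that polynomial complexity alone forces a positive level of distribution.

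\begin{prop}\label{prop:level}
Let $\cF$ have polynomial complexity with exponent $A$, and put $k=4A$. Let $Q\ge1$ be an integer, and let $I$ consist of $N\ge Q^{2k+1}$ consecutive integers. Then every average $F$ of $\cF$ satisfies
\[
\sum_{Q\le q<2Q}\big|\E_{n\in I}\,e_q(n)F(n)\big|\ll_{\cF}Q^{-1/(3k)}.
\]
\end{prop}
\begin{proof}
By the triangle inequality we may assume that $F\in\cF$. The left side equals $\E_{n\in I}w(n)F(n)$, with $w$ as in Lemma~\ref{lem:correlation} and suitable signs $\alpha_q$. Put $L=\lceil Q^{2/k}\rceil\le Q$. Since $|w|\le Q$,
\[
\E_{n\in I}w(n)F(n)=\E_{n\in I}\E_{h\le L}w(n+h)F(n+h)+O(QL/N).
\]
For each $n$ we replace $F(n+\cdot)$ by an element of $\mathcal C_L$. As $k$ is even, Lemma~\ref{lem:correlation} and H\"older's inequality give $\E_{n\in I}|w(n+h)|\ll Q^\eps$. So the replacement costs $O(Q^\eps/L)$. Bounding the maximum over $\mathcal C_L$ by the $\ell^k$ norm, we obtain
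\begin{equation}\label{eq:union}
\E_{n\in I}w(n)F(n)\le\Big(\sum_{c\in\mathcal C_L}\E_{n\in I}\big(\E_{h\le L}w(n+h)c(h)\big)^k\Big)^{1/k}+O(Q^{-2/k+\eps}).
\end{equation}
Expand the $k$-th power. There are $O_k(L^{k/2})$ tuples $(h_1,\dots,h_k)$ in which every entry is repeated. By Lemma~\ref{lem:correlation}, each $c$ therefore contributes
\[
\ll Q^\eps\big(L^{-k/2}+Q^{-1}\big)\ll Q^{-1+\eps}.
\]
Finally $|\mathcal C_L|\ll L^A\ll Q^{1/2}$. So the right side of \eqref{eq:union} is $O(Q^{-1/(2k)+\eps})$.
\end{proof}

\begin{prop}\label{prop:sieve}
Let $\cF$ have polynomial complexity with exponent $A$, and put $\theta=1/(16A+2)$. Let $\Psi\ge0$ be an average of $\cF$, and let $I$ consist of $N\ge2$ consecutive integers. Then for every integer $Q\ge1$,
\begin{equation}\label{eq:sieve}
\frac{\log N}{N}\sum_{p\in I}\Psi(p)\le\frac1\theta\sum_{q<Q}3^{\omega(q)}\big|\E_{n\in I}\,e_q(n)\Psi(n)\big|+O_{\cF}\big(Q^{-\theta}+N^{-1/2}\big).
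\end{equation}
\end{prop}
\begin{proof}
Put $R=N^\theta$ and $\Sigma=\sum_{q\le R}1/\phi(q)$, where $\phi$ is Euler's function. Then $\Sigma\ge\sum_{n\le R}1/n\ge\log R$. Selberg's weight is
\[
\nu(n)=\frac1\Sigma\Big(\sum_{q\le R}(-1)^{\omega(q)}e_q(n)\Big)^2 .
\]
If $p>R$, then $(-1)^{\omega(q)}e_q(p)=1/\phi(q)$ for all $q\le R$, so $\nu(p)=\Sigma\ge\theta\log N$. Hence the left side of \eqref{eq:sieve} is at most $\theta^{-1}\E_{n\in I}\nu(n)\Psi(n)+O(N^{-1/2})$.

We have $e_p^2=\frac1{p-1}+\frac{p-2}{p-1}e_p$. Writing $q_1=ag$ and $q_2=bg$ with $g=\gcd(q_1,q_2)$, we get
\[
e_{q_1}e_{q_2}=\sum_{cl=g}\frac1{\phi(l)}\Big(\prod_{p\mid c}\frac{p-2}{p-1}\Big)e_{abc}.
\]
A given $q$ has $3^{\omega(q)}$ factorizations $q=abc$, and for each of them the sum over $l$ is at most $\Sigma$. Thus
\[
\nu=\sum_{q\le R^2}\beta_qe_q,\qquad|\beta_q|\le3^{\omega(q)}.
\]
The terms with $q<Q$ give the main term in \eqref{eq:sieve}. We split the others into ranges $2^iQ\le q<2^{i+1}Q$ with $2^iQ\le R^2$. Proposition~\ref{prop:level} applies to each range, because $R^2=N^{1/(2k+1)}$ for $k=4A$. Since $3^{\omega(q)}\ll q^\eps$ and $\theta<1/(3k)$, these terms contribute $O(Q^{-\theta})$.
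\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We may assume that $N$ is large. By Lemma~\ref{lem:complexity}, Proposition~\ref{prop:sieve} applies to $\Psi=\Phi^2$ on $I\cap\Z$, with $\theta$ depending only on $\dim G$. Put $a=\E_{n\in I\cap\Z}\Phi(n)^2+1/N$. Since $3^{\omega(q)}\le q^2$, the right side of \eqref{eq:sieve} is $O(Q^3a+Q^{-\theta}+a^{1/2})$. With $Q=\lceil a^{-1/4}\rceil$ this is $O(a^{\theta/4})$.

It remains to pass from integers to real times. The function $\Phi$ is $\ell$-Lipschitz for some $\ell=\ell(f,\cB)\ge1$. So $|\Phi|\ge|\Phi(n)|/2$ on $[n,n+|\Phi(n)|/(2\ell)]$, which gives $|\Phi(n)|^3\le8\ell\int_n^{n+1}\Phi^2$. By H\"older's inequality,
\[
a\ll\Big(\frac1N\int_I\Phi(t)^2\,dt+\frac1N\Big)^{2/3}.
\]
This proves \eqref{eq:transfer} with $\delta=\theta/6$.
\end{proof}

By the Cauchy--Schwarz inequality and the bound $\pi(N)\gg N/\log N$, every average $\Phi$ of $\cF(f,\cB)$ also satisfies
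\begin{equation}\label{eq:transfer2}
\big|\E_{p\le N}\Phi(p)\big|^2\le C'\Big(\frac1N\int_0^N\Phi(t)^2\,dt+\frac1N\Big)^{\delta},\qquad C'=C'(X,f,\cB).
\end{equation}

\section{Proof of Theorem~\ref{thm:exceptional}}\label{sec:exceptional}
We begin by recalling the results on unipotent flows that we need. Let $\tilde\Gamma$ be a lattice in a connected Lie group $\tilde G$, let $\tilde X=\tilde G/\tilde\Gamma$ with base point $\tilde x=e\tilde\Gamma$, and let $W=\exp(\R\zeta)$ be a unipotent flow.

Let $\mathcal H$ be the set of closed connected subgroups $L\le\tilde G$ such that $L\cap\tilde\Gamma$ is a lattice in $L$, and the group generated by the unipotent flows contained in $L$ acts ergodically on $L\tilde x$. This orbit is closed, and we denote its $L$-invariant probability measure by $\mu_L$. Put $N(L,W)=\{g:W\subset gLg^{-1}\}$, and let $T_L$ be the image in $\tilde X$ of
\[
N(L,W)\setminus\bigcup_{L'\in\mathcal H,\ L'\subsetneq L}N(L',W).
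\]
Finally, let $v_L\in\bigwedge^{\dim L}\tilde\fg$ span the top exterior power of the Lie algebra $\fl$ of $L$. The group $\tilde G$ acts on $\bigwedge^{\dim L}\tilde\fg$ through $\Ad$.

\begin{thm}[{Ratner \cite{Ra1}, in the form of \cite[Theorems 2.1, 2.2]{MS}}]\label{thm:ratner}
The set $\mathcal H$ is countable. Every $W$-invariant probability measure on $\tilde X$ is carried by $\bigcup_LT_L$. The ergodic components of its restriction to $T_L$ have the form $g\mu_L$ with $g\in N(L,W)$.
\end{thm}

\begin{thm}[{Dani--Margulis \cite[Theorems 6.1, 3.4]{DM}, Shah \cite[Theorem 4.1]{Sh96}}]\label{thm:linear}
\leavevmode
\begin{enumerate}
\item The measures $\frac1T\int_0^T\delta_{\exp(t\zeta')\tilde x}\,dt$, where $\ad\zeta'$ is nilpotent and $T>0$, form a tight family.
\item For $L\in\mathcal H$, the orbit $\tilde\Gamma v_L$ is closed and discrete.
\item Let $L\in\mathcal H$, let $C\subset T_L$ be compact, and let $\eps>0$. There is a compact set $\mathcal D\subset\{v:v\wedge\zeta=0\}$ with the following property. For every neighborhood $\mathcal U$ of $\mathcal D$ there is a neighborhood $\mathcal V$ of $C$ such that, whenever $\ad\zeta'$ is nilpotent and $T>0$, either
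\[
\big|\{t\in(0,T):\exp(t\zeta')\tilde x\in\mathcal V\}\big|<\eps T,
\]
or there is $\gamma\in\tilde\Gamma$ with $\exp(t\zeta')\gamma v_L\in\mathcal U$ for all $t\in(0,T)$.
\end{enumerate}
\end{thm}

These statements contain no rate. They nevertheless resolve distances of order $1/T$, because a polynomial of bounded degree that is bounded on $[0,T]$ has derivative $O(1/T)$ at the origin.

\begin{lem}[Key Lemma]\label{lem:key}
Let $x$ and $S$ be as in Theorem~\ref{thm:exceptional}. Suppose that $\xi_i,\xi_i'\in S$ converge to the same element $\xi\in S$, and that $N_i\|\xi_i-\xi_i'\|\to\infty$. Then
\[
\lambda_i:=\frac1{N_i}\int_0^{N_i}\delta_{(\exp(t\xi_i)x,\ \exp(t\xi_i')x)}\,dt\longrightarrow\mu\times\mu .
\]
\end{lem}
\begin{proof}
After conjugating $\Gamma$ we may assume that $x=e\Gamma$. Put $\tilde G=G\times G$, $\tilde\Gamma=\Gamma\times\Gamma$, $\zeta=(\xi,\xi)$ and $\zeta_i=(\xi_i,\xi_i')$, and let $\Delta G$ be the diagonal subgroup. We repeatedly use the following consequence of Baire's theorem: if $L_1,L_2$ are closed subgroups, $L_1$ is connected and $L_1z\subset L_2z$ for some $z\in\tilde X$, then $L_1\subset L_2$.

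By Theorem~\ref{thm:linear}(1) we may pass to a subsequence and assume that $\lambda_i$ converges to a probability measure $\lambda$. It is $W$-invariant, since $\zeta_i\to\zeta$ and $N_i\to\infty$. Let $L\in\mathcal H$ be any group with $\lambda(T_L)>0$.

\emph{Step 1: a conjugate of $L$ contains the diagonal.}
Choose a compact set $C\subset T_L$ and $\eps>0$ with $\lambda(C)>\eps$, and let $\mathcal D$ be as in Theorem~\ref{thm:linear}(3). By part (2) of that theorem, $\mathcal D$ has a compact neighborhood $\mathcal U$ such that $\mathcal U\cap\tilde\Gamma v_L$ is a finite subset of $\mathcal D$. The corresponding $\mathcal V$ satisfies $\lambda_i(\mathcal V)>\eps$ for large $i$. So there are $\gamma_i\in\tilde\Gamma$ with $\exp(t\zeta_i)\gamma_iv_L\in\mathcal U$ for $0\le t\le N_i$. Taking $t=0$, we see that along a subsequence $\gamma_iv_L$ is a fixed vector $\gamma v_L\in\mathcal D$. We replace $L$ by $\gamma L\gamma^{-1}$. Then $\zeta\in\fl$, and
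\begin{equation}\label{eq:bounded}
\sup_i\ \sup_{0\le t\le N_i}\|\exp(t\zeta_i)v_L\|<\infty .
\end{equation}
The closed set $L\tilde x$ contains $W\tilde x$, which is dense in $\Delta G\,\tilde x$ because $\xi\in\cN_x$. Hence $\Delta G\subset L$. It follows that $\fm=\{Y:(0,Y)\in\fl\}$ is an ideal of $\fg$, and that
\[
\fl=\{(Y,Y'):Y-Y'\in\fm\}.
\]

\emph{Step 2: a constraint on $\fm$.}
Let $Y_1,\dots,Y_D$ be a basis of $\fg$, and let $v_\fm$ span the top exterior power of $0\times\fm$. We may take $v_L=\bigwedge_a(Y_a,Y_a)\wedge v_\fm$. Put $g=\exp(t\xi_i)$ and $g'=\exp(t\xi_i')$. The element $(g,g)$ acts unipotently on $\fl$, so it fixes $v_L$. The map
\[
\Theta_i(t)=\Ad(g'g^{-1})=e^{t\ad\xi_i'}e^{-t\ad\xi_i}
\]
has determinant $1$ on $\fm$. Therefore
\[
\exp(t\zeta_i)v_L=(e,g'g^{-1})v_L=\bigwedge_a\big(Y_a,\Theta_i(t)Y_a\big)\wedge v_\fm .
\]
The part of this vector with exactly $D-1$ factors from $\fg\times0$ is
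\[
\sum_a\pm\bigwedge_{b\ne a}(Y_b,0)\wedge\big(0,\Theta_i(t)Y_a\big)\wedge v_\fm .
\]
By \eqref{eq:bounded}, the image of each $\Theta_i(t)Y_a$ in $\fg/\fm$ is thus bounded on $[0,N_i]$, uniformly in $i$. It is a polynomial in $t$ of degree at most $2D$. So its derivative at $0$, which is the image of $[\xi_i'-\xi_i,Y_a]$, is $O(1/N_i)$. Let $\eta$ be a limit point of the unit vectors $(\xi_i'-\xi_i)/\|\xi_i'-\xi_i\|$. Since $N_i\|\xi_i'-\xi_i\|\to\infty$, we conclude that
\begin{equation}\label{eq:eta}
[\eta,\fg]\subset\fm .
\end{equation}

\emph{Step 3: case (a).}
A semisimple Lie algebra has no center, so $\fm\ne0$ by \eqref{eq:eta}. Hence $L$ contains $\Delta G$ and $\{e\}\times G_1$ for a non-trivial connected normal subgroup $G_1$. By irreducibility the closed orbit $L\tilde x$ is dense, so $L=\tilde G$. This holds for every $L$ with $\lambda(T_L)>0$. Theorem~\ref{thm:ratner} now gives $\lambda=\mu\times\mu$.

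\emph{Step 4: case (b).}
Here $\eta$ is a non-zero multiple of $\xi$. Put $U=\exp(\R\xi)$. By \eqref{eq:eta}, the group $U\times U$ preserves $\fl$. It acts unipotently, so it lies in the stabilizer $J$ of $v_L$. The set $J\tilde\Gamma=\{g:g^{-1}v_L\in\tilde\Gamma v_L\}$ is closed by Theorem~\ref{thm:linear}(2), and it is dense because $U\Gamma$ is dense in $G$. So $J=\tilde G$, and $L$ is normal.

Thus every $L$ with $\lambda(T_L)>0$ is normal and contains $\Delta G$. In particular, all its orbits are closed and $W$-invariant. There is only one such group. Indeed, if $L_1$ and $L_2$ are two of them, Theorem~\ref{thm:ratner} provides a point $z$ with $L_1z=\overline{Wz}\subset L_2z$. So $L_1\subset L_2$, and the reverse inclusion follows by symmetry. Hence $\lambda$ is $L$-invariant.

A normal subgroup containing $\Delta G$ contains $[G,G]\times[G,G]$. So $\mathbb T=\tilde G/L\tilde\Gamma$ is a connected abelian Lie group of finite volume, that is, a torus. Each fiber of $\tilde X\to\mathbb T$ is an $L$-orbit with a unique invariant probability measure. It therefore suffices to show that $\lambda$ projects to the Haar measure of $\mathbb T$.

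A non-trivial character of $\mathbb T$ has the form $\chi(g,g')=\chi_0(g)^{-1}\chi_0(g')$, where $\chi_0$ is a non-trivial character of $G$ which is trivial on $\Gamma$. Since $U\Gamma$ is dense, $\chi_0(\exp t\xi)=e^{\sqrt{-1}\,\alpha t}$ with $\alpha\ne0$. Writing $\xi_i=s_i\xi$ and $\xi_i'=s_i'\xi$, we get
\[
\Big|\int\chi\,d\lambda_i\Big|\le\frac{2}{|\alpha|\,N_i\,|s_i-s_i'|}\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:cover}
Let $\xi_*\in S$, let $f$ be a test function with vanishing integral, and let $\eps>0$. There are a bounded neighborhood $V$ of $\xi_*$ in $S$ and constants $K,M$ such that, for every $N\ge M$, the set
\[
E_N=\big\{\xi\in V:\ |\E_{p\le N}f(\exp(p\xi)x)|>\eps\big\}
\]
can be covered by $K$ balls of radius $M/N$ with centers in $V$.
\end{prop}
\begin{proof}
Write $F_\xi(t)=f(\exp(t\xi)x)$, and let $\cB$ be the unit ball around $\xi_*$ in $\cN$. With $C'$ and $\delta$ as in \eqref{eq:transfer2}, choose an integer $K\ge2$ such that $C'(3/K)^\delta<\eps^2$. By Lemma~\ref{lem:key} there are a neighborhood $V\subset\cB$ of $\xi_*$ in $S$ and a number $M\ge K$ such that
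\begin{equation}\label{eq:orthogonal}
\Big|\frac1N\int_0^NF_\xi(t)F_{\xi'}(t)\,dt\Big|\le\frac1K\qquad\text{whenever }\xi,\xi'\in V\text{ and }\|\xi-\xi'\|\ge\frac MN .
\end{equation}
Suppose that $N\ge M$ and that $E_N$ contains $K$ points $\xi_1,\dots,\xi_K$ at mutual distances at least $M/N$. For suitable signs, $\Phi=\frac1K\sum_k\pm F_{\xi_k}$ satisfies $\E_{p\le N}\Phi(p)>\eps$. On the other hand, $\frac1N\int_0^N\Phi^2\le2/K$ by \eqref{eq:orthogonal}. This contradicts \eqref{eq:transfer2}. So a maximal $M/N$-separated subset of $E_N$ has fewer than $K$ points, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exceptional}]
Convergence of probability measures to $\mu$ can be checked on countably many test functions $f$ with vanishing integral. For each such $f$ and each $\eps\in\{1,\frac12,\frac13,\dots\}$, countably many of the neighborhoods $V$ from Proposition~\ref{prop:cover} cover $S$. So only countably many triples $(f,\eps,V)$ have to be considered. Fix one of them.

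For (i), put $N_j=(1+\eps)^j$. By the prime number theorem, for large $j$ and $N_j\le N\le N_{j+1}$, the averages of $F_\xi$ over $p\le N$ and over $p\le N_j$ differ by at most $3\eps$. Hence every $\xi\in V$ with $\limsup_N|\E_{p\le N}F_\xi(p)|>4\eps$ lies in infinitely many of the sets $E_{N_j}$. For every $s>0$ we have
\[
\sum_jK\,(M/N_j)^s<\infty .
\]
So these $\xi$ form a set of Hausdorff dimension zero. Taking the union over all triples proves (i).

For (ii), pass to a subsequence of the given $N_j$ along which each of the $K$ centers converges in $\fg$. A point of $V$ other than these $K$ limits lies in only finitely many of the sets $E_{N_j}$. A diagonal argument gives one subsequence that works for all triples. Along it, $\PP_{N_j}(\xi,x)\to\mu$ for every $\xi\in S$ outside the countable set of all the limits.
\end{proof}

\section{Proof of Theorem~\ref{thm:horospherical}}\label{sec:horospherical}
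Write $u_j(t)=\exp(t\xi_j)$. The group $H$ is simply connected and nilpotent, and $u_1$ is central in it. The set $H_j=u_1(\R)\cdots u_j(\R)$ is a normal subgroup of $H$, and Lebesgue measure in these coordinates is a Haar measure on $H_j$. Let $m_j$ be its normalized restriction to $[0,N_1]\times\dots\times[0,N_j]$, with $m_0=\delta_e$. Put
\[
\sigma_j=\E_{p_{j+1}\le N_{j+1}}\cdots\E_{p_d\le N_d}\ \delta_{u_{j+1}(p_{j+1})\cdots u_d(p_d)x},\qquad\tau_j=m_j*\sigma_j ,
\]
with $\sigma_d=\delta_x$. Thus the first $j$ coordinates in $\tau_j$ are real and the others are prime. Limits are taken along the given admissible sequence, and we must show that $\tau_0\to\mu$. We start from equidistribution at real times.

\begin{thm}[{Shah \cite[Corollary 1.3]{Sh94}}]\label{thm:shah}
If $Hx$ is dense in $X$, then $m_d*\delta_x\to\mu$ as $\min_jN_j\to\infty$.
\end{thm}

Admissibility enters only through the following estimate.

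\begin{lem}\label{lem:conjugation}
For $j\ge2$ and $|s|\le1$, conjugation by $u_j(sN_j)$ changes $m_{j-1}$ by $O(|s|)$ in total variation, uniformly along the admissible sequence.
\end{lem}
\begin{proof}
The structure constants of $\mathfrak h$ in the basis $(N_k\xi_k)$ are bounded. Use the coordinates $t_k/N_k$ on $H_{j-1}$. By the Baker--Campbell--Hausdorff formula, the conjugation is given by polynomials in $s$ and in these coordinates, with bounded degrees and coefficients. It preserves volume, and it is the identity when $s=0$. So it maps the unit cube onto a set of volume $1$ inside the $O(|s|)$-neighborhood of the cube.
\end{proof}

In the next two lemmas $f$ is a test function with vanishing integral, and $\cF=\cF(f,\{\xi_1,\dots,\xi_d\})$. The implied constants do not depend on the auxiliary parameters $T$, $r$ and $K$.

\begin{lem}\label{lem:descent}
Let $3\le j\le d$. If $\tau_j\to\mu$, then $\tau_{j-1}\to\mu$.
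\end{lem}
\begin{proof}
For $T>0$ put $f_T=\frac1T\int_0^Tf\circ u_1(s)\,ds$. The first coordinate in $\tau_{j-1}$ is real, so
\begin{equation}\label{eq:smoothing}
\tau_{j-1}(f)=\tau_{j-1}(f_T)+O(T/N_1).
\end{equation}
Since $u_1$ is central, $\Phi_y(t)=f_T(u_j(t)y)$ is an average of $\cF$ for every $y\in X$.

Split $(0,N_j]$ into $r$ intervals $I=(a,a+N_j/r]$, and put $\rho_I=\delta_{u_j(-a)}*m_{j-1}*\delta_{u_j(a)}*\sigma_j$. By Lemma~\ref{lem:conjugation}, for $t\in I$ the measures $m_{j-1}*\delta_{u_j(t)}*\sigma_j$ and $\delta_{u_j(t)}*\rho_I$ differ by $O(1/r)$ in total variation. Averaging over prime $t$ and over real $t$ gives
\begin{align*}
\tau_{j-1}(f_T^2)&=\frac1{\pi(N_j)}\sum_I\int\sum_{p\in I}\Phi_y(p)^2\,d\rho_I(y)+O(1/r),\\
\tau_j(f_T^2)&=\frac1r\sum_I\int\frac1{|I|}\int_I\Phi_y(t)^2\,dt\,d\rho_I(y)+O(1/r).
\end{align*}
Once $N_j\ge2r^2$, we have $|I|/\log|I|\ll\pi(N_j)/r$. Theorem~\ref{thm:transfer} and Jensen's inequality then give
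\[
\tau_{j-1}(f_T^2)\ll\big(\tau_j(f_T^2)+1/r\big)^\delta+1/r .
\]
Pass to the limit along the boxes, and then let $r\to\infty$. By \eqref{eq:smoothing} and the Cauchy--Schwarz inequality, $\limsup|\tau_{j-1}(f)|^2\ll\mu(f_T^2)^\delta$. The right side tends to $0$ as $T\to\infty$, since $u_1$ is ergodic.
\end{proof}

The last two real coordinates are removed together. This is where we need $d\ge2$.

\begin{lem}\label{lem:two}
If $\tau_2\to\mu$, then $\tau_0\to\mu$.
\end{lem}
\begin{proof}
Put $P(y)=\E_{p\le N_2}f(u_2(p)y)$ and $\rho=m_1*\sigma_2$. The flows $u_1$ and $u_2$ commute. So
\[
\tau_0(f)=\int\E_{p\le N_1}P(u_1(p)y)\,d\sigma_2(y),
\]
and $t\mapsto P(u_1(t)y)$ is an average of $\cF$. By \eqref{eq:transfer2} and Jensen's inequality, $\tau_0(f)^2\ll(\rho(P^2)+1/N_1)^\delta$. It thus suffices to prove that $\rho(|P|)\to0$.

Fix an integer $K\ge1$. For $y\in X$ define
\[
\Phi_y(t)=\frac1K\sum_{k=1}^K\pm f\big(u_2(t)u_1(k)y\big),
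\]
where the $k$-th sign is that of $P(u_1(k)y)$. This is again an average of $\cF$, and $\E_{p\le N_2}\Phi_y(p)=\frac1K\sum_k|P(u_1(k)y)|$. Translation by $u_1(k)$ changes $\rho$ by $O(K/N_1)$ in total variation, so
\begin{equation}\label{eq:signs}
\rho(|P|)=\int\E_{p\le N_2}\Phi_y(p)\,d\rho(y)+O(K/N_1).
\end{equation}
Write $A_T\varphi=\frac1T\int_0^T\varphi\circ u_2(t)\,dt$ and $f_{kl}=(f\circ u_1(k))\cdot(f\circ u_1(l))$. Then
\begin{equation}\label{eq:square}
\frac1{N_2}\int_0^{N_2}\Phi_y(t)^2\,dt\le\frac1{K^2}\sum_{k,l=1}^K|A_{N_2}f_{kl}(y)| .
\end{equation}
For fixed $T$ we have $A_{N_2}f_{kl}=A_{N_2}A_Tf_{kl}+O(T/N_2)$. Also $\rho(A_{N_2}\varphi)=\tau_2(\varphi)$ for every bounded $\varphi$. Hence
\[
\limsup\rho(|A_{N_2}f_{kl}|)\le\limsup\tau_2(|A_Tf_{kl}|)=\mu(|A_Tf_{kl}|).
\]
As $T\to\infty$ the right side tends to $|\mu(f_{kl})|$, since $u_2$ is ergodic. Combining this with \eqref{eq:signs}, \eqref{eq:square}, \eqref{eq:transfer2} and Jensen's inequality, we obtain
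\[
\limsup\rho(|P|)^2\ll\Big(\frac1{K^2}\sum_{k,l=1}^K\big|\langle f\circ u_1(k-l),f\rangle_{L^2(\mu)}\big|\Big)^\delta .
\]
This tends to $0$ as $K\to\infty$, since $u_1$ is mixing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horospherical}]
By Theorem~\ref{thm:shah}, $\tau_d\to\mu$. Applying Lemma~\ref{lem:descent} for $j=d,\dots,3$ gives $\tau_2\to\mu$. Lemma~\ref{lem:two} then gives $\tau_0\to\mu$.
\end{proof}

\section{Proof of Theorem~\ref{thm:every}}\label{sec:every}
Here we need a constant that does not depend on $f$ or $\cB$. We therefore return to Proposition~\ref{prop:sieve} and evaluate its main term with the following standard fact.

\begin{lem}\label{lem:progressions}
Let $Y$ be the quotient of a connected semisimple Lie group by a lattice, with invariant probability measure $\mu_Y$. Let $y\in Y$ have a dense orbit under a unipotent flow $v_t$. Then for all integers $q\ge1$ and $a$, the sequence $(v_{qn+a}y)_{n\ge1}$ equidistributes with respect to $\mu_Y$.
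\end{lem}
\begin{proof}
By the Jacobson--Morozov theorem, the flow $v_t$ is conjugate to $v_{st}$ for every $s>0$. A non-zero eigenvalue would therefore give uncountably many eigenvalues, which is impossible in the separable space $L^2(\mu_Y)$. The flow is ergodic, so the map $v_q$ is ergodic too. A limit point $\lambda$ of the empirical measures of our sequence is $v_q$-invariant. By Ratner's theorem it satisfies $\frac1q\int_0^qv_t\lambda\,dt=\mu_Y$. So $\lambda$ is a probability measure, and $\lambda=\mu_Y$ because ergodic measures are extreme points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Let $\Psi\ge0$ be an average of a family of polynomial complexity, and suppose that $\Psi$ has the same limiting mean $\bar\Psi$ along every arithmetic progression. Then the terms with $q>1$ in \eqref{eq:sieve} tend to $0$ as $N\to\infty$. Letting $Q\to\infty$ afterwards and using the prime number theorem, we get
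\begin{equation}\label{eq:domination}
\limsup_{N\to\infty}\E_{p\le N}\Psi(p)\le\bar\Psi/\theta .
\end{equation}
By Lemma~\ref{lem:complexity}, a single $\theta=\theta(\dim G)$ serves for all the families $\cF(f,\cB)$ and $\cF(f,\cB)\cdot\cF(f,\cB)$.

For (i), let $f\ge0$ be a test function and put $\Psi(n)=f(\exp(n\xi)x)$. By Lemma~\ref{lem:progressions} and \eqref{eq:domination},
\[
\limsup_{N\to\infty}\int f\,d\PP_N(\xi,x)\le\mu(f)/\theta .
\]
This gives the bound with $C=1/\theta$. Taking $f$ equal to $1$ outside a large compact set, with $\mu(f)$ small, shows that no mass escapes.

For (ii), choose a non-zero $\varphi\in C_c^\infty(\mathcal O)$ with $0\le\varphi\le1$. Put $\kappa=\mu(\varphi)$, $f=\kappa-\varphi$ and $F(t)=f(\exp(t\xi)x)$. Call $m$ \emph{bad} if $\exp(mp\xi)x\in\mathcal O$ for only finitely many primes $p$. In that case $F(mp)=\kappa$ for all large $p$.

Fix an integer $K>2/(\theta\kappa^2)$. By Lemma~\ref{lem:key} there is $\eta>0$ such that
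\begin{equation}\label{eq:dilates}
\limsup_{N\to\infty}\Big|\frac1N\int_0^NF(t)F(st)\,dt\Big|\le\frac1K\qquad(1<s\le1+\eta).
\end{equation}
Suppose that $m_1<\dots<m_K\le(1+\eta)m_1$ are all bad, and put $\Phi(t)=\frac1K\sum_kF(m_kt)$. Then $\Phi(p)=\kappa$ for all large $p$.

For each pair $k,l$, the orbit of $(x,x)$ under the flow generated by $(m_k\xi,m_l\xi)$ equidistributes in an orbit of a closed connected subgroup $L\le G\times G$. Both marginals of the limit measure are $\mu$, so $L$ projects onto both factors. Its radical then has trivial projections, and so $L$ is semisimple. By Lemma~\ref{lem:progressions}, the mean of $F(m_kn)F(m_ln)$ along any arithmetic progression equals its mean over real times.

By \eqref{eq:dilates}, $\Phi^2$ therefore has the same mean along all progressions, and this mean is at most $2/K$. Now \eqref{eq:domination} gives $\kappa^2\le2/(\theta K)$, contrary to the choice of $K$. So every interval $[M,(1+\eta)M]$ contains fewer than $K$ bad integers, and there are $O(\log M)$ bad integers up to $M$. In particular some prime is not bad, which proves the last assertion.
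\end{proof}

\begin{thebibliography}{99}
\bibitem{An} K.~Andritsch, \emph{Density of almost squares of horospherical orbits in non-uniform quotients of $SL_2(\R)\times SL_2(\R)$}, arXiv:2609.24752.
\bibitem{Bo88} J.~Bourgain, \emph{An approach to pointwise ergodic theorems}, Lecture Notes in Math. 1317, Springer, 1988, 204--223.
\bibitem{Bo89} J.~Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989), 291--311.
\bibitem{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler, \emph{Disjointness of Moebius from horocycle flows}, Dev. Math. 28, Springer, 2013, 67--83.
\bibitem{DM} S.~G. Dani and G.~A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16, Part 1 (1993), 91--137.
\bibitem{FKR} G.~Forni, A.~Kanigowski and M.~Radziwi\l\l, \emph{Horocycle flow at product of two primes}, arXiv:2409.16687.
\bibitem{Go} A.~Gorodnik, \emph{Open problems in dynamics and related fields}, J. Mod. Dyn. 1 (2007), 1--35.
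\bibitem{GT} B.~Green and T.~Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux 18 (2006), 147--182.
\bibitem{KR} A.~Kanigowski and M.~Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, arXiv:2510.21964.
\bibitem{Ka16} A.~Katz, \emph{On mixing and sparse ergodic theorems}, arXiv:1612.01146.
\bibitem{Ka19} A.~Katz, \emph{Quantitative disjointness of nilflows from horospherical flows}, arXiv preprint, 2019.
\bibitem{LMW} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. (2) 204 (2026).
\bibitem{Ma} G.~A. Margulis, \emph{Problems and conjectures in rigidity theory}, Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 161--174.
\bibitem{Mc} T.~McAdam, \emph{Almost-primes in horospherical flows on the space of lattices}, arXiv:1802.08764.
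\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. (2) 123 (1986), 311--333.
\bibitem{Mo} C.~C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. 88 (1966), 154--178.
\bibitem{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995), 149--159.
\bibitem{RR} O.~Ramar\'e and I.~Z. Ruzsa, \emph{Additive properties of dense subsets of sifted sequences}, J. Th\'eor. Nombres Bordeaux 13 (2001), 559--581.
\bibitem{Ra1} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. (2) 134 (1991), 545--607.
\bibitem{Ra2} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.
\bibitem{Sa} P.~Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study, 2011.
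\bibitem{SU} P.~Sarnak and A.~Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015), 575--618.
\bibitem{Sh94} N.~A. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994), 711--732.
\bibitem{Sh96} N.~A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996), 105--125.
\bibitem{St} L.~Streck, \emph{Non-concentration of primes in $\Gamma\backslash PSL_2(\R)$}, arXiv:2303.07781.
\bibitem{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) 172 (2010), 989--1094.
\bibitem{Wi} M.~Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. 64 (1988), 315--336.
\bibitem{Zh} C.~Zheng, \emph{On the density of some sparse horocycles}, arXiv:2108.08567.
\end{thebibliography}

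\end{document}
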